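\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gu}{\mathfrak{u}}
\newcommand{\gd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Soliton resolution in subsonic cones for nearly integrable nonlinear Schrödinger equations with non-zero condition at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

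\begin{abstract}
We describe the long-time behaviour of large solutions of non-integrable defocusing Schrödinger equations on a non-zero background. Fix an energy level and a subsonic cone. If the nonlinearity is close enough to the Gross--Pitaevskii one, then every solution below this level resolves, inside the cone, into finitely many dark or black solitons. The number of solitons and their approximate speeds are given by the Zakharov--Shabat spectrum of the initial datum. The datum may vanish, and we assume no decay, genericity or closeness to solitons. The proof rests on a coercive monotonicity formula for solutions of arbitrary size.
\end{abstract}

\section{Introduction}

We consider the equation
\begin{equation}\label{NLS}\tag{$NLS$}
i\partial_t\Psi+\partial_x^2\Psi+\Psi f(|\Psi|^2)=0,\qquad (t,x)\in\R^2,
\end{equation}
with $|\Psi|\to1$ as $|x|\to\infty$. The integrable Gross--Pitaevskii equation corresponds to $f_0(\rho)=2(1-\rho)$, for which the speed of sound is $2$. Throughout, $f$ is real and
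\begin{equation}\label{H}\tag{H}
f\in C^\infty(\R_+),\qquad f(1)=0,\qquad \eps:=\|f-f_0\|_{C^6(\R_+)}\le1 .
\end{equation}
We write $\rho=|\psi|^2$, $\eta=1-\rho$, $e=|\psi_x|^2+\eta^2$, and work in the energy set
\[
\mathcal X=\Big\{\psi\in H^1_{\rm loc}(\R)\ :\ \cE(\psi):=\int_\R e<\infty\Big\}.
\]
Set $F(\rho)=\int_\rho^1f=(1-\rho)^2G(\rho)$, so that $|G-1|\le\eps/2$. Each $\psi_0\in\mathcal X$ generates a unique global solution $\Psi\in\psi_0+C(\R,H^1)$. It depends continuously on $\psi_0$, keeps any additional regularity, and conserves $\int|\Psi_x|^2+F(\rho)$; see \cite{Zh,Ga}. Hence $\cE(\Psi(t))\le3\cE(\psi_0)$. In particular $\Psi$ is bounded and uniformly continuous on $\R^2$, with bounds that depend only on $\cE(\psi_0)$.

For $|c|<2$ let $\nu_c=\sqrt{4-c^2}$. If $\eps$ is small, \eqref{NLS} has a travelling wave $\gu_c(x-ct)$, which we construct in Subsection~\ref{s:gauge}. For $f=f_0$ it is $\gu_c=-\frac12\big(\nu_c\tanh(\nu_cx/2)+ic\big)$. One expects every finite energy solution to split into such waves and into radiation, which travels at least at the speed of sound.

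In the integrable case, asymptotic stability in the energy space is due to Béthuel, Gravejat and Smets \cite{BGS} for $c\ne0$, and to Gravejat and Smets \cite{GS} for $c=0$. New proofs and refinements appear in \cite{KM,HM,HZ}. Cuccagna and Jenkins \cite{CJ} proved the resolution in subsonic cones by inverse scattering, for data in weighted spaces. For general $f$, Berthoumieu \cite{Be} proved the asymptotic stability of waves with speed close to that of sound, as part of a programme to describe large-time dynamics without scattering methods. He later treated well-prepared chains of such waves (see the account in \cite{HM}). These non-integrable results all concern solutions that start close to solitons.

The global perturbation theory of the cubic equation on the line goes back to Deift and Zhou \cite{DZ}; see also \cite{CLT}. It concerns the zero background, weighted data and perturbations of higher order, and there are no solitons. Here solitons are present, the data are arbitrary, and the perturbation may change even the linear and quadratic terms of the equation at the background.

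We write the Zakharov--Shabat operator \cite{ZS} in the real-linear form
\[
L_\psi w=-2i\,(w_x-\psi\overline w).
\]
It is self-adjoint on $L^2(\R,\mathbb C)$ for the real scalar product. Its spectrum in $(-2,2)$ consists of isolated simple eigenvalues.

\begin{thm}\label{main}
Let $E>0$, $\sigma\in(0,2)$ and $\mu>0$. There exists $\eps_0>0$ with the following property. Let $f$ satisfy \eqref{H} with $\eps\le\eps_0$, and let $\Psi$ be any solution of \eqref{NLS} with $\cE(\Psi(0))\le E$. Then there is $\sigma_1\in(\sigma,2)$ such that the following holds.

\smallskip\noindent
(i) The number $N$ of eigenvalues of $L_{\Psi(t)}$ in $[-\sigma_1,\sigma_1]$ does not depend on $t\ge0$. These eigenvalues $\lambda_1(t)<\dots<\lambda_N(t)$ satisfy $|\lambda_j(t)-\lambda_j(0)|\le\mu$ for all $t\ge0$.

\smallskip\noindent
(ii) There exist speeds $c_j^\infty$ and Lipschitz functions $X_j$, $1\le j\le N$, with
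\[
|c_j^\infty-\lambda_j(0)|\le\mu,\qquad X_j(t)/t\to c_j^\infty,\qquad X_{j+1}(t)-X_j(t)\to+\infty ,
\]
such that $\mathcal R(t,x)=\prod_{j=1}^N\gu_{c_j^\infty}(x-X_j(t))$ satisfies
\begin{gather}
\sup_{|y|\le\sigma t}\ \inf_{\varphi\in\R}\|\Psi(t)-e^{i\varphi}\mathcal R(t)\|_{L^\infty(y-1,y+1)}\underset{t\to+\infty}{\longrightarrow}0,\label{unif}\\
\frac1\tau\int_0^\tau\int_{|y|\le\sigma t}\inf_{\varphi\in\R}\|\Psi(t)-e^{i\varphi}\mathcal R(t)\|^2_{H^1(y-1,y+1)}\,dy\,dt\underset{\tau\to+\infty}{\longrightarrow}0.\label{mean}
\end{gather}
\end{thm}

\begin{rem}
Since $\|\Psi\|_{L^\infty}$ is bounded in terms of $E$, the difference $f-f_0$ need only be small on a compact interval. So the theorem covers the cubic-quintic law $f_0+\epsilon(1-\rho^2)$ and the saturable law $f_0/(1+\epsilon\rho)$ for small $\epsilon>0$. It also covers every equation $iu_t+u_{xx}=g(|u|^2)u$, with $g$ smooth and $g'(0)>0$, on a background of small density $\rho_0$. Indeed, rescaling gives $f(\rho)=2\big(g(\rho_0)-g(\rho_0\rho)\big)/\big(\rho_0g'(0)\big)$.
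\end{rem}

\begin{rem}
The number $\eps_0$ does not depend on the gaps between eigenvalues. The solitons may therefore collide, have equal limiting speeds, or emerge arbitrarily late.
\end{rem}

\begin{rem}
The number $\eps_0$ does depend on $E$ and $\sigma$, and we make no claim about the region $|x|>\sigma t$. Convergence in the energy norm is obtained only in time average.
\end{rem}

The proof has three ingredients. We first replace the phase of $\Psi$ by an angle that is defined even where $\Psi$ vanishes, and that is exactly adapted to the travelling waves of \eqref{NLS}. We then show that the associated momentum has a coercive flux, whatever the size of the solution. Finally we show that solitons with close speeds repel each other, which lets us control nearly multiple eigenvalues for all time.

From now on $E$ is fixed, speeds lie in a compact subset of $(-2,2)$, and $\eps$ is small. Constants may depend on $E$, on this compact set, and on the numbers $\gamma$ and $K$ below. We write $z\cdot z'=\operatorname{Re}(\bar zz')$.

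\subsection{A substitute for the hydrodynamic framework}\label{s:gauge}

Let $\Gamma=\Gamma_c:\R\to\mathbb C$ solve
\[
\Gamma''=G'(|\Gamma|^2)\Gamma,\quad \Gamma(0)=-ir,\quad\Gamma'(0)=\sqrt{G(r^2)},\quad\text{where }2r\sqrt{G(r^2)}=c .
\]
Then $|\Gamma'|^2=G(|\Gamma|^2)$, $\im(\overline\Gamma\Gamma')=c/2$ and $\Gamma(-a)=-\overline{\Gamma(a)}$. If $a_x=-(1-|\Gamma(a)|^2)$, the function $u=\Gamma(a)$ satisfies
\begin{equation}\label{TW}
-icu_x+u_{xx}+uf(|u|^2)=2\eta\,(G-|\Gamma'|^2)\Gamma=0 .
\end{equation}
The choice $a(0)=0$ defines $\gu_c$. We set
\[
T(a,\beta,c)=\Gamma_c(a)+\frac{i\beta}{\operatorname{Re}\Gamma_c'(a)},\qquad H=1-|T|^2 .
\]
On bounded sets, $T=a+i(\beta-c/2)+O(\eps)$ in $C^4$, and $\im(\overline{T_a}T_\beta)=1$. Thus $(a,\beta)$ are area-preserving coordinates on a disc that contains the values of $\Psi$. The even function $H(\cdot,0,c)$ has two simple zeros $\pm\sa(c)$. Both $2\sa(c)$ and $k(c):=-H_a(\sa(c),0,c)$ are Lipschitz in $c$ and equal to $\nu_c+O(\eps)$.

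A \emph{gauge} for $\psi$ on an interval $I$ consists of a number $c$ and a function $\alpha:I\to\R$ such that
\begin{equation}\label{gauge}
\alpha_x=2\beta,\qquad\text{where } e^{-i\alpha}\psi=T(a,\beta,c).
\end{equation}
This is a scalar differential equation for $\alpha$. To a gauge we attach
\[
U=a_x+\eta,\qquad \gd=(U^2+\beta^2+\beta_x^2)^{1/2},\qquad q=-2\beta U,
\]
and a positive solution $m$ of $m_x=-H_am$. The defect $\gd$ vanishes for $\psi=\gu_c$ and $\alpha=0$. The function $w=\sqrt m\,e^{i\alpha/2}$ satisfies
\begin{equation}\label{quasi}
|(L_\psi-c)w|\le C\eps|w| .
\end{equation}
We call a gauge \emph{flat} if it is built with the chart $T$ of $f_0$. Flat gauges correspond exactly to non-zero solutions of $L_\psi w=cw$, and we call $\alpha$ the angle of $w$.

For $f=f_0$, the map $\psi\mapsto(\beta,U)$ is a Miura transformation to the Kaup--Broer system, which goes back to Jaulent and Miodek \cite{JM}. Holmer and Zhang \cite{HZ} use it near one soliton, in the spirit of \cite{MV,BK}. The curved chart and the use of this map for large solutions appear to be new.

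Since $2iT=H_\beta T_a-H_aT_\beta$, we have
\begin{equation}\label{W}
W:=e^{-i\alpha}\psi_x+\eta T_a=(U+\beta H_\beta)T_a+(\beta_x-\beta H_a)T_\beta .
\end{equation}
Together with $\eta_x=H_a(U-\eta)+H_\beta\beta_x$, this gives
\begin{gather}
|\psi_x|\le C(|\eta|+\gd),\qquad \gd\le C(|\psi_x|+|\eta|+|\beta|),\label{pt}\\
|(m\beta)_x|\le Cm|\psi_x|,\qquad |(\eta/m)_x|\le C\gd/m .\label{ode}
\end{gather}
As $T$ preserves area, there are smooth bounded functions $S,S_1$ of $(a,\beta,c)$ such that
\begin{equation}\label{form}
\im(\overline T\,dT)=-2\beta\,da+dS+S_1\,dc,\quad\text{whence}\quad \im(\overline\psi\psi_x)=q+(\alpha+S)_x .
\end{equation}
So $q$ is a renormalized momentum density.

A gauge is \emph{$K$-admissible with peak} $x_0\in I\cup\{+\infty\}$ if
\[
m(y)\le Ke^{-|x-y|/K}m(x)\quad\text{whenever $x$ lies between $y$ and $x_0$.}
\]
The peak $+\infty$ is used only with $I=\R$. An admissible gauge remains admissible, with a larger $K$, under changes of $(c,\alpha)$ and of the chart that are small in the uniform norm.

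\begin{lem}\label{adm}
For a $K$-admissible gauge, $\gd$ and $a-\sa(c)\sgn(x_0-x)$ are bounded in $L^2(I)$. If $x$ lies between $y$ and $x_0$, then
\begin{equation}\label{rate}
m(y)/m(x)=\exp\big(-k(c)|x-y|+O(|x-y|^{1/2})\big).
\end{equation}
\end{lem}

\begin{proof}
We integrate the first bound in \eqref{ode} from the ends of $I$ towards the peak:
\begin{equation}\label{beta}
|\beta(x)|\le Ce^{-\operatorname{dist}(x,\partial I)/K}+C\int e^{-|x-y|/K}|\psi_x(y)|\,dy .
\end{equation}
The integral runs over the part of $I$ beyond $x$, as seen from the peak. Hence $\beta$, $\gd$, $a_x$ and $H(a,0,c)=\eta+O(\beta)$ are bounded in $L^2$. It follows that the set $\{|a^2-\sa^2|\ge\sa^2/2\}$ is covered by a bounded number of unit intervals. On each remaining interval $a$ has a constant sign. Since $m_x/m=2a+O(\eps)$, admissibility bounds the length over which this sign differs from $\sgn(x_0-x)$. This proves the bound on $a$, and \eqref{rate} follows from the Cauchy--Schwarz inequality.
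\end{proof}

\subsection{The Zakharov--Shabat spectrum}

We use three classical facts.

(S1) We have $L_\psi^2w=4(-w_{xx}+\rho w+\psi_x\overline w)$, so
\begin{equation}\label{square}
\|L_\psi w\|_{L^2}^2\ge4\int|w_x|^2+(1-|\eta|-|\psi_x|)|w|^2 .
\end{equation}
By the min-max principle and the Lieb--Thirring inequality for $L^2$ potentials, the number of eigenvalues in a compact subset of $(-2,2)$ is bounded in terms of $\cE(\psi)$.

(S2) The Gross--Pitaevskii flow is isospectral \cite{ZS}. Along \eqref{NLS}, only the term $i(f-f_0)\Psi$ therefore contributes to the variation of an eigenvalue, and $|\dot\lambda|\le C\eps$.

(S3) For $|c|<2$, the equation $L_\psi w=cw$ has a non-zero solution that is square integrable at $-\infty$, and one that is square integrable at $+\infty$. Each is unique up to a real factor. Their angles $\alpha_L(x,c)$ and $\alpha_R(x,c)$ are continuous in $c$, the first strictly increasing and the second strictly decreasing. They agree modulo $2\pi$ exactly when $c$ is an eigenvalue. For $c<c'$, the function $\alpha_L(\cdot,c')-\alpha_L(\cdot,c)$ crosses $2\pi\Z$ only upwards, and the number of crossings equals the number of eigenvalues in $(c,c')$. See \cite{We,Te}.

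\subsection{Sketch of the proof}

We state two propositions, proved in Sections~\ref{s:mono} and~\ref{s:cluster}, and deduce Theorem~\ref{main} from them.

\subsubsection{A monotonicity formula for large solutions}

Monotonicity of a localized momentum is a basic tool in \cite{BGS,Be}, following Martel and Merle \cite{MM}. It requires the solution to be small where the momentum is cut. Here a spectral condition replaces smallness.

\begin{prop}\label{wall}
Let $|c|<2$ and $\gamma>0$. There exist $\theta,C>0$ such that the following holds for small $\eps$. Assume that $c$ is at distance at least $\gamma$ from the spectrum of $L_{\Psi(t)}$ on some time interval. Then there is a unique gauge $(c,\alpha)$ on $\R$ with $|\alpha-\alpha_L(\cdot,c)|\le C\eps$, and it is $C$-admissible with peak $+\infty$. Moreover, there are weights $\omega_{t,y}(x)\asymp e^{-0.9\nu_c|x-y|}$ of integral one such that
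\[
p(t,x)=\int_x^\infty q,\qquad \cI(t,y)=\int_\R\omega_{t,y}\,p(t,\cdot)
\]
are bounded and continuous, and for every $C^1$ path with $|\dot y-c|\le\theta$,
\begin{equation}\label{wallineq}
\cI(t_2,y(t_2))-\cI(t_1,y(t_1))\ge\frac1C\int_{t_1}^{t_2}\!\!\int_\R\omega_{t,y(t)}\,e\,dx\,dt\qquad(t_1\le t_2).
\end{equation}
\end{prop}

\subsubsection{Clusters of eigenvalues}

Fact (S2) controls the spectrum only for times $o(1/\eps)$. The next result holds on time intervals of any length.

\begin{prop}\label{cluster}
Let $\gamma>0$ and $|c_*|+\gamma<2$. For every small enough $\delta>0$ the following holds. Assume that $\eps\le\delta$ and that, for all $t$ in an interval $\mathcal T$,
\begin{equation}\label{C}\tag{C}
\begin{gathered}
\text{the spectrum of $L_{\Psi(t)}$ in $(c_*-\gamma,c_*+\gamma)$ consists of}\\
\text{$n\ge1$ eigenvalues, all in $[c_*-\delta,c_*+\delta]$.}
\end{gathered}
\end{equation}
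(a) The oscillations on $\mathcal T$ of the largest and of the smallest of these eigenvalues tend to $0$ with $\eps$, uniformly in $\Psi$ and $\mathcal T$.

\smallskip\noindent
(b) If $\mathcal T=\R_+$, there are speeds $c_j^\infty$, phases $\varphi_j(t)$ and Lipschitz functions $X_j(t)$, $1\le j\le n$, with the following properties as $t\to+\infty$. Each $c_j^\infty$ is within $C\eps+o(1)$ of one of the $n$ eigenvalues, and $X_{j+1}-X_j\to+\infty$. Locally uniformly in $(s,x)$, we have $X_j(t+s)-X_j(t)\to c_j^\infty s$ and
\begin{equation}\label{local}
e^{-i\varphi_j(t)}\Psi(t+s,X_j(t)+x)\longrightarrow\gu_{c_j^\infty}(x-c_j^\infty s).
\end{equation}
The $x$-derivatives in \eqref{local} converge in $L^2_{\rm loc}(\R^2)$.
\end{prop}

\subsubsection{Confinement of the spectrum}

Suppose that Theorem~\ref{main} fails for a sequence $(f_l,\Psi_l)$ with $\eps_l\to0$. We show that its conclusion holds for large $l$ along a subsequence, which is a contradiction.

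By (S1) we may assume that the eigenvalues of $L_{\Psi_l(0)}$ converge, with multiplicities, to a discrete subset $\Lambda$ of $(-2,2)$. Choose $\sigma_1\in(\sigma,2)$ with $\pm\sigma_1\notin\Lambda$, and let $\Lambda_1=\Lambda\cap(-\sigma_1,\sigma_1)$. Choose $\gamma$ so that each point of $\Lambda_1\cup\{\pm\sigma_1\}$ is at distance at least $4\gamma$ from the other points of $\Lambda\cup\{\pm\sigma_1,\pm2\}$. Take $\delta<\gamma$ such that Proposition~\ref{cluster} applies at each point of $\Lambda_1$, and let $\mathcal O$ be the open $\delta$-neighbourhood of $\Lambda_1$.

We claim that, for large $l$, the spectrum never meets $[-\sigma_1-\gamma,\sigma_1+\gamma]\setminus\mathcal O$. Otherwise let $t_l$ be the first time at which it does. By Proposition~\ref{cluster}(a), the eigenvalues that start in $\mathcal O$ move by $o(1)$ on $[0,t_l]$. So the contact occurs at an endpoint, say at $c_*=\sigma_1+\gamma$.

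For $t\le t_l$ let $\mu_1(t)\le\mu_2(t)\le\dots$ be the eigenvalues in $[c_*,2)$, completed by the value $2$. They are continuous in $t$. After extraction, $\min_{[0,t_l]}\mu_i$ has a limit for each $i$. Let $n\ge1$ be the largest index for which this limit is $c_*$; it is finite by (S1). Then $\mu_{n+1}\ge c_*+\gamma'$ on $[0,t_l]$ for some fixed $\gamma'\in(0,\gamma)$, and $\mu_1(s_l),\dots,\mu_n(s_l)\to c_*$ at some times $s_l\le t_l$. We apply Proposition~\ref{cluster}(a), with $\gamma'$, on the largest interval $[s,s_l]\subset[0,s_l]$ on which \eqref{C} holds. By continuity $s=0$ for large $l$, and $\mu_n(0)\to c_*$. This contradicts $c_*\notin\Lambda$ and proves the claim.

Statement (i) now follows from Proposition~\ref{cluster}(a). Part (b), applied at each point of $\Lambda_1$, provides the $N$ speeds and positions in (ii). It remains to show that the cone contains nothing else.

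\subsubsection{End of the proof of Theorem~\ref{main}}

Fix a large $l$. Proposition~\ref{wall} applies on $\R_+$ with $c=\pm\sigma_1$, and we mark the corresponding objects by $\pm$. Choose $\sigma_2\in[\sigma_1-\theta,\sigma_1)$ larger than $\sigma$ and than all the $|c_j^\infty|$.

Call a family of points $(t,y)$ \emph{quiet} if $\Psi(t,y+\cdot)$ approaches the set of constants of modulus one, locally uniformly. By \eqref{beta}, an admissible gauge on $\R$ for such a constant has $(a,\beta)=(\sa,0)$. So near quiet points $(a^\pm,\beta^\pm)\to(\sa(\pm\sigma_1),0)$ locally uniformly. Hence $\cI^\pm=p^\pm+o(1)$ there, and $\alpha^+-\alpha^-$ tends modulo $2\pi$ to a fixed value, which is bounded away from $2\pi\Z$. The same holds as $y\to\pm\infty$ at fixed $t$. By \eqref{form} and (S3), at quiet points
\begin{equation}\label{integer}
p^--p^+=\big[\alpha^+-\alpha^-+S^+-S^-\big]_y^{+\infty}\in2\pi\{0,\dots,N\}+o(1).
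\end{equation}

By \eqref{wallineq}, $\cI^\pm(t,\pm\sigma_2t)$ has a limit $\ell_\pm$, and the local energy is integrable in time along both rays. By uniform continuity the rays are quiet. So there are integers $N_\pm\in[0,N]$ such that
\[
\cI^-(t,\sigma_2t)\to\ell_++2\pi N_+,\qquad \cI^+(t,-\sigma_2t)\to\ell_--2\pi N_- .
\]
Consider a segment of speed $\pm\sigma_1$ that starts on one ray at time $s$ and ends on the other. As $s\to\infty$, the increase of $\cI^\pm$ along it has a limit $\Delta^\pm$, and
\begin{equation}\label{budget}
\Delta^++\Delta^-=2\pi(N_--N_+)\le2\pi N .
\end{equation}

The segment crosses each soliton. We claim that the increase of $\cI^\pm$ while it passes from distance $R$ on one side of $X_j$ to distance $R$ on the other tends to
\[
\pi_j^\pm:=\mp\int_\R q^\pm[\gu_{c_j^\infty}]
\]
when $s\to\infty$ and then $R\to\infty$. Indeed, we shall see in Section~\ref{s:mono} that $p^\pm=\alpha^\pm+S^\pm-\Pi$ up to a constant, where
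\begin{equation}\label{Pi}
\begin{aligned}
\Pi_x&=\im(\overline\Psi\Psi_x),\\
\Pi_t&=\im(\overline\Psi\Psi_t)-|\Psi_x|^2+F=\tfrac12\rho_{xx}-2|\Psi_x|^2+\rho f+F .
\end{aligned}
\end{equation}
By \eqref{local} and the uniqueness of the gauges, the increments of $p^\pm$ near $X_j$ converge to those of the travelling wave. For that wave $\Pi_t+c_j^\infty\Pi_x=0$, since $|\gu_c'|^2=F$. So its $p^\pm$ depends only on $x-c_j^\infty t$, and the claim follows.

By \eqref{quasi}, $L_{\gu_c}$ has an eigenvalue within $C\eps$ of $c$. The computation in \eqref{integer} therefore gives $\pi_j^++\pi_j^-\ge2\pi$. By monotonicity $\Delta^\pm\ge\sum_j\pi_j^\pm$, and \eqref{budget} forces equality. The solitons thus account for the whole increase of $\cI^\pm$. By \eqref{wallineq}, the segment $y_s(t)$ of speed $\sigma_1$ satisfies
\begin{equation}\label{nothing}
\lim_{R\to\infty}\limsup_{s\to\infty}\int_{\{t\,:\,\min_j|y_s(t)-X_j(t)|\ge R\}}\int_\R\omega_{t,y_s(t)}\,e\,dx\,dt=0 .
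\end{equation}

Every point $(t,y)$ with $|y|\le\sigma t$ lies on such a segment, with $s\asymp t$. Hence any family of these points with $t\to\infty$ and $\min_j|y-X_j(t)|\to\infty$ is quiet. With \eqref{local}, this proves \eqref{unif}.

Finally, the squared $H^1(y-1,y+1)$ distance to the constants of modulus one is at most $C\int_{y-1}^{y+1}e$. Integrating \eqref{nothing} in $s$ thus controls the part of \eqref{mean} at distance more than $R$ from the solitons. The remaining part is controlled by the convergence of the derivatives in \eqref{local}. This proves Theorem~\ref{main}.\qed

\section{Monotonicity properties of \eqref{NLS}}\label{s:mono}

In this section and the next we compute with solutions such that $\Psi_x\in H^\infty$. The final estimates are integrated in time and involve only the energy. On compact time intervals the spectral assumptions survive approximation, up to a small change of $E,\gamma,\delta$, and the gauges depend continuously on $\Psi$. So the estimates extend to all solutions in $\mathcal X$.

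\subsection{Evolution of a gauge}

Consider a time-dependent gauge $(c(t),\alpha(t,x))$. The equations \eqref{Pi} are compatible by \eqref{NLS}, and they define $\Pi$ up to a constant. Set
\[
\cP=\Pi-\alpha-S,\qquad J=-\cP_t,\qquad V=c+2\beta,\qquad b=\beta-c/2 .
\]
Then $\cP_x=q$, so $J$ is the flux of $q$. Define $\kappa$ by
\begin{equation}\label{kappa}
\alpha_t=2T_a\cdot W-\eta\big(|T_a|^2-G(\rho)\big)-2c\beta+\kappa .
\end{equation}
Note that $|T_a|^2-G(\rho)=O(\eps|\beta|)$. By \eqref{form}, $J=|\Psi_x|^2-F+\eta\alpha_t+2\beta a_t-S_1\dot c$. With \eqref{W} and \eqref{kappa} this becomes
\begin{equation}\label{J}
J=|W|^2+2\beta(a_t-c\eta)+\eta\kappa-S_1\dot c .
\end{equation}

\begin{lem}\label{evol}
We have
\begin{gather}
(m\kappa)_x=m\big((1+O(\eps))\dot c+O(\eps\gd^2)\big),\label{ek}\\
a_t+ca_x=-(\beta_x+2a\beta+r_1)_x+r_0,\label{ea}
\end{gather}
where $|r_1|\le C\eps\gd$ and $|r_0|\le C(\eps\gd+\eps\gd^2+|\kappa|+|\dot c|)$. Moreover
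\begin{multline}\label{flux}
J-Vq=U^2-4b\beta U+4\beta^2+3\beta_x^2-2(\beta\beta_x+\beta r_1)_x\\
+O\big(\eps\gd^2+(|\eta|+|\beta|)|\kappa|+|\dot c|\big).
\end{multline}
\end{lem}

\begin{proof}
With $P=W-\eta T_a$, equation \eqref{NLS} reads
\[
T_aa_t+T_\beta\beta_t+\dot c\,\partial_cT=i\big(P_x+2i\beta P+(f-\alpha_t)T\big).
\]
We solve for $a_t,\beta_t$, and insert \eqref{kappa} and $2\beta_t=\alpha_{tx}$. The terms $T_a\cdot W_x$ cancel, and we obtain
\begin{align*}
\kappa_x-H_a\kappa&=\Sigma+(1+O(\eps))\dot c,\\
a_t+ca_x&=-(T_\beta\cdot W)_x+\mathcal A-\tfrac12H_\beta\kappa+O(|\dot c|).
\end{align*}
Here $\Sigma$ and $\mathcal A$ are polynomials of degree at most two in $(U,\beta_x)$. Their coefficients are functions of $(a,\beta,c)$ that differ from those of $f_0$ by $O(\eps)$ in $C^2$.

For $f=f_0$ we have $W=Z_1+iZ_2$, with $Z_1=U-2b\beta$ and $Z_2=\beta_x+2a\beta$. Also $\eta_x=2a\eta-2aZ_1-2bZ_2$ and $\alpha_t=2Z_1-2c\beta+\kappa$. Hence
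\begin{align*}
\beta_t-\tfrac12\dot c&=Z_{1,x}-\eta_x-2\beta Z_2+(2\eta-\alpha_t)a=Z_{1,x}-c\beta_x-a\kappa,\\
a_t&=-Z_{2,x}-2\beta(Z_1-\eta)-(2\eta-\alpha_t)b=-Z_{2,x}-ca_x+b\kappa .
\end{align*}
So $\Sigma=\mathcal A=0$ for $f_0$, and in general their coefficients are $O(\eps)$ in $C^2$. By \eqref{TW}, the relations $\alpha=\beta=U=0$ define a local travelling wave through any value of $a$, and for it $\kappa=0$. Therefore $\Sigma$ and $\mathcal A$ vanish when $\gd=0$. This gives \eqref{ea}.

For \eqref{ek} we must show that the part of $\Sigma$ that is linear in $(\beta,\beta_x,U)$ vanishes too. Near $x=0$, take $(\beta,U)=\tau(\beta_1,U_1)$ with arbitrary smooth $\beta_1,U_1$, and take any value of $a(0)$. This determines $a$, $\alpha$ and $\psi$, with $\alpha(0)=0$. The function $\psi+it(\psi_{xx}+f\psi)$ solves \eqref{NLS} at $t=0$. Extend the gauge to small $t$, with $c$ constant and $\kappa(0,0)=0$. At $t=0$ the identity $q_t+J_x=0$ holds, with $J$ given by \eqref{J}.

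For $\tau=0$ we recover the travelling wave, so $\beta_t$, $U_t$, $W$ and $a_t-c\eta$ are $O(\tau)$, together with their $x$-derivatives. At the origin the identity thus reduces to $\eta\Sigma=O(\tau^2)$. The linear part of $\Sigma$ vanishes whenever $H(a,0,c)\ne0$, hence always by continuity.

Finally, \eqref{J} gives $J-Vq=|W|^2+4\beta^2U+2\beta(a_t+ca_x)+\eta\kappa-S_1\dot c$. We insert \eqref{ea}, the expansion $|W|^2=(U-2b\beta)^2+(\beta_x+2a\beta)^2+O(\eps\gd^2)$, and
\begin{equation}\label{ric}
a_x-a^2=U-1+b^2+O(\eps).
\end{equation}
This yields \eqref{flux}.
\end{proof}

\subsection{The virial estimate}

The quadratic part of \eqref{flux} is, up to normalization, the linear virial of Kowalczyk and Martel \cite{KM}. The cubic term has no sign and is not small. We compensate for it with a weight that depends on the solution. Write $\Delta(x)=\operatorname{dist}(x,\partial I)$, with $\Delta=\infty$ if $I=\R$.

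\begin{prop}\label{virial}
Let $|c_*|<2$, $\nu=\nu_{c_*}$ and $K\ge1$. There exist $\theta,\delta_0,C>0$ such that the following holds. Consider a time-dependent $K$-admissible gauge on $I(t)$. Assume that the finite endpoints of $I$ have speed at most $3$ and are at distance at least $2$ from the peak, and that
\[
\eps+|c-c_*|+|\dot c|\le\delta_0,\qquad|\kappa|\le\delta_0+Ke^{-\Delta/K}.
\]
Let $X(t)\in I(t)$ satisfy $|\dot X-c_*|\le\theta$. Then there are a weight $\omega\asymp e^{-0.9\nu|x-X|}$ of integral one and a number $\cI$ with $|\cI|\le\sup_I|\cP|+C$, both depending on the path only through $X(t)$, such that
\begin{equation}\label{vir}
\frac{d\cI}{dt}\ge\frac1C\int_I\omega\gd^2-C|\dot c|-C\int_I\omega(|\eta|+|\beta|)|\kappa|-C\int_{\mathcal Z}\omega\gd^2 .
\end{equation}
Here $\mathcal Z=\{x\in I:\Delta(x)\le\theta^{-2}\}$. If $I=\R$, then $\cI=-\int\omega\cP$.
\end{prop}

\begin{proof}
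We take $\delta_0\le\theta^2$. Implicit constants are independent of $\theta$ until it is fixed in Step 3.

\smallskip\noindent\underline{Step 1. An almost conserved density.} Let $\zeta$ be a smooth cut-off that is supported in $I$, equals $1$ on $I\cap\{\Delta\ge1\}$, and moves with the endpoints. Set
\[
\hat a=\zeta a+(1-\zeta)\tfrac\nu2\sgn(x_0-x),\qquad\hat V=c+2\zeta\beta,\qquad\hat m=\exp\Big(2\int^x\hat a\Big).
\]
Let $M_-=\int_{-\infty}^x\hat m$, $M_+=\int_x^\infty\hat m$, $h_\pm=\hat m/M_\pm$ and $h=h_-+h_+$, with $h_+=0$ if $x_0=+\infty$. The function $1/h$ is a diagonal Green's function, as in the conservation laws of \cite{KV}.

Say that a function is of type $(*)$ if it is the sum of a bounded element of $L^2$ and a term $O(\delta_0)$. By Lemma~\ref{adm}, $2\hat a-\nu\sgn(x_0-x)$ is of type $(*)$. The formula
\[
\frac1{h_-(x)}=\int_0^\infty\exp\Big(-2\int_{x-y}^x\hat a\Big)dy
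\]
shows that on $x<x_0$ we have $h_-\asymp1$ and $h_--\nu$ is of type $(*)$. On $x>x_0$ we have $h_-\le Ce^{-\nu(x-x_0)/2}$. The function $h_+$ behaves symmetrically. Hence $h\asymp1$, and $h-\nu$ and $\hat Vh-c_*\nu$ are of type $(*)$.

From $\partial_xh_\pm=h_\pm(2\hat a\pm h_\pm)$ we get
\begin{equation}\label{s0}
s_0:=\frac{h_x}{2h}=\hat a+\frac{h_+-h_-}2,\qquad \partial_xs_0-s_0^2=\hat a_x-\hat a^2+\frac{h^2}4 .
\end{equation}

Let $r=\hat a_t+\frac12(\hat V_x+2\hat a\hat V)_x$. By \eqref{ea}, $r=\hat r_0+\partial_x\hat r_1$, where $\hat r_0$ and $\hat r_1$ have $L^1(x-1,x+1)$ norm at most $C\delta_0+Ce^{-\Delta(x)/C}$. Since $\big((\hat m_t+(\hat V\hat m)_x)/\hat m\big)_x=2r$, an integration by parts gives
\[
\partial_th_-+(\hat Vh_-)_x=2h_-(x)\int_{-\infty}^x\frac{M_-(y)}{M_-(x)}\,r(y)\,dy .
\]
The kernel and its $y$-derivative are $O(e^{-|x-y|/C})$, and a similar formula holds for $h_+$. So $\varrho:=h_t+(\hat Vh)_x$ obeys the same local $L^1$ bound as $\hat r_0$ and $\hat r_1$.

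\smallskip\noindent\underline{Step 2. The weight.} Let $\mathcal K(x)=\frac12\sgn(x)e^{-\theta|x|}$ and $\mathcal M(x)=\frac\theta2e^{-\theta|x|}$. Then $(\mathcal K*g)_x=g-\mathcal M*g$, and $\mathcal M*g=O(\sqrt\theta)$ if $g$ is of type $(*)$. Set
\[
\xi=\nu(x-X)+\mathcal K*(h-\nu).
\]
We have $|\xi-\nu(x-X)|\le C\theta^{-1/2}$, $\xi_x=h+O(\sqrt\theta)$ and $\xi_{xx}=h_x+O(\sqrt\theta)$. Also $\xi_t=-\hat Vh+\mathcal M*(\hat Vh)-\nu\dot X+\mathcal K*\varrho$, so
\begin{equation}\label{transport}
\xi_t+\hat V\xi_x=O\big(\sqrt\theta+e^{-\theta\Delta}\big).
\end{equation}
Let $\Phi'$ be the multiple of $\cosh^{-9/5}(\cdot/2)$ with integral one, and set $\omega=\partial_x\Phi(\xi)$. The function $g=\Phi''/\Phi'=-\frac9{10}\tanh(\cdot/2)$ satisfies $1+2g'-g^2\ge0$. By \eqref{s0}, the bounded function $s=s_0+\frac12hg(\xi)$ satisfies $\omega_x=(2s+O(\sqrt\theta))\omega$ and
\begin{equation}\label{sineq}
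s_x-s^2=\hat a_x-\hat a^2+\tfrac14h^2(1+2g'-g^2)+O(\sqrt\theta)\ge\hat a_x-\hat a^2-C\sqrt\theta .
\end{equation}

\smallskip\noindent\underline{Step 3. Coercivity.} Define $\hat\cP$ on $\R$ by $\hat\cP_x=\zeta q$ and $\hat\cP=\cP$ where $\zeta=1$. Set $\cI=-\int\omega\hat\cP$. We have $\hat\cP_t=-\zeta J+\int^x(\zeta_xJ+\zeta_tq)$, where the integral starts in $\{\zeta=1\}$. Hence
\[
\frac{d\cI}{dt}=\int\zeta\omega(J-Vq)+\int\zeta\,\Phi'(\xi)(\xi_t+V\xi_x)q+\dots
\]
The dots stand for terms that contain derivatives of $\zeta$. By \eqref{flux} they are bounded by the last three terms of \eqref{vir}, and so are all contributions of $\mathcal Z$ below. Outside $\mathcal Z$ the second integrand is $O(\sqrt\theta\,\omega\gd^2)$, by \eqref{transport}.

In the first integral we insert \eqref{flux}, integrate the derivative by parts, and add $2\int(\zeta\omega s\beta^2)_x=0$. By \eqref{sineq} and \eqref{ric}, the integrand is then at least $\omega\mathcal Q-C\sqrt\theta\,\omega\gd^2$, up to the terms in $\kappa$ and $\dot c$. Here
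\begin{align*}
\mathcal Q&=U^2-4b\beta U+4\beta^2+2\beta^2(U-1+b^2)+3\beta_x^2+8s\beta\beta_x+6s^2\beta^2\\
&=(U+c\beta-\beta^2)^2+\beta^4+\tfrac12\nu_c^2\beta^2+\tfrac13\beta_x^2+6\big(s\beta+\tfrac23\beta_x\big)^2 .
\end{align*}
Since $\beta$ is bounded, $\mathcal Q\ge\gd^2/C$. We conclude by taking $\theta$ small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{wall}]
The gauge is constructed in Lemma~\ref{gap}. As $\dot c=0$, \eqref{ek} and \eqref{rate} give
\[
|\kappa(x)|\le C\eps\int_{-\infty}^xe^{-0.95\nu_c(x-y)}\gd^2\,dy .
\]
So Proposition~\ref{virial} applies, and $\int\omega|\kappa|\le C\eps\int\omega\gd^2$ can be absorbed. The flux $J$ vanishes at $+\infty$, so $p=-\cP$ up to a constant, and $|p|\le\int\gd^2\le C$. Integrating the second bound in \eqref{ode} from $+\infty$ gives $|\eta(x)|\le C\int_x^\infty e^{-0.95\nu_c(y-x)}\gd\,dy$. With \eqref{pt} we obtain $\int\omega e\le C\int\omega\gd^2$, and \eqref{wallineq} follows.
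\end{proof}

\section{Dynamics of a cluster}\label{s:cluster}

We now prove Proposition~\ref{cluster}. We assume \eqref{C} and $\eps\le\delta$, and write $\nu=\nu_{c_*}$. The symbol $o(1)$ denotes a quantity that tends to $0$ with $\delta$, uniformly in $\Psi$ and $t$.

\subsection{The modulation parameters}

An eigenfunction of $L_\Psi$ may be spread over several distant solitons. We therefore give each soliton its own gauge, on intervals that overlap.

Fix a smooth even function $\phi$ that is non-increasing on $\R_+$, equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Fix a smooth $\chi\ge0$ of integral one, supported in $(0,\ell)$, where $\ell$ is a small constant. Define $\Omega_j$ by
\[
e^{i\Omega_j}=\Gamma_{c_{j+1}}(\sa(c_{j+1}))\big/\Gamma_{c_j}(-\sa(c_j)).
\]
If $c_j,c_{j+1}=c_*+o(1)$, then $2(1-\cos\Omega_j)=\nu^2+o(1)$. The next lemma is proved in Appendix~\ref{app}.

\begin{lem}\label{mod}
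There is $K$ such that, for every large $A$ and for $\delta$ small depending on $A$, the following holds. There are points $X_1<\dots<X_n$, with $d_j:=X_{j+1}-X_j\to\infty$ as $\delta\to0$, and $K$-admissible gauges $(c_j,\alpha_j)$ on
\[
I_j=\big[X_j-\tfrac56d_{j-1},\,X_j+\tfrac56d_j\big]\qquad(d_0=d_n=\infty).
\]
They satisfy $c_j=c_*+o(1)$, their peaks are within $A/2$ of $X_j$, and
\begin{gather}
\int\phi\Big(\frac{x-X_j}A\Big)a_j\,dx=0,\label{centre}\\
\int_{I_j\cap I_{j+1}}\chi(|x-Y|)(\alpha_j-\alpha_{j+1})\,dx\equiv\Omega_j\pmod{2\pi}\label{bc}
\end{gather}
at both endpoints $Y$ of $I_j\cap I_{j+1}$. These objects are $C^1$ functions of $\Psi(t)$ in the uniform norm.
\end{lem}

Let $d_*=\min_jd_j$, with $d_*=\infty$ if $n=1$. Normalize $\int_{I_j}m_j=1$. After a cut-off, the functions $\sqrt{m_j}e^{i\alpha_j/2}$ are $n$ almost orthonormal approximate eigenfunctions, by \eqref{quasi}. Hence
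\begin{equation}\label{match}
\text{the $c_j$ equal the $n$ eigenvalues, in some order, up to }C(\eps+e^{-d_*/C}).
\end{equation}

Let $B_j^+$ and $B_j^-$ be the values of $m_j\kappa_j$ at the right and left ends of $I_j$. They are zero at an infinite end. Set
\[
D_j=\int_{I_j}e^{-0.9\nu|x-X_j|}\gd_j^2,\qquad \cN=\sum_j\big(D_j+|B_j^+|+|B_j^-|\big).
\]
Integrating \eqref{ek} and using \eqref{rate}, we find
\begin{gather}
(1+O(\eps))\dot c_j=B_j^+-B_j^-+O(\eps D_j),\qquad|m_j\kappa_j|\le C\cN,\label{cdot}\\
\Big|\kappa_j(x)-\frac{B_j^\pm}{m_j(x)}\Big|\le C|\dot c_j|+C\eps\int e^{-0.95\nu|x-y|}\gd_j^2\,dy .\label{kloc}
\end{gather}
In \eqref{kloc} the sign is $+$ on the right of the peak and $-$ on its left, and the integral runs from $x$ to the corresponding end of $I_j$. Differentiating \eqref{bc} and using \eqref{kappa} gives
\begin{equation}\label{bcdot}
\begin{gathered}
\int_{I_j\cap I_{j+1}}\chi(|x-Y|)(\Theta_j-\Theta_{j+1})=O(|\dot c_j|+|\dot c_{j+1}|),\\
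\Theta=\kappa+2T_a\cdot W+O\big((|\dot Y-c|+\eps)|\beta|\big).
\end{gathered}
\end{equation}

\begin{lem}\label{apriori}
If $A$ is a large constant and $\delta$ is small, Proposition~\ref{virial} applies to each gauge, with $X=X_j$. Moreover $|\kappa_j|\le C$ and
\begin{equation}\label{Xdot}
|\dot X_j-c_j|\le C\sqrt\cN .
\end{equation}
After adding a constant to $\cP_j$, we also have $|\cP_j|\le C$ at all times.
\end{lem}

\begin{proof}
Let $\mathsf k$ be the largest value of $|\kappa_j|$ at a finite end of $I_j$, over all $j$. By \eqref{cdot} and \eqref{kloc},
\[
\dot c_j=o(1)(1+\mathsf k),\qquad|\kappa_j|\le o(1)(1+\mathsf k)+K\mathsf ke^{-\Delta/K}.
\]
Differentiating \eqref{centre} gives $\int\phi\,(a_t+\dot X_ja_x)=0$, and Lemma~\ref{adm} gives $\int\phi\,a_x=-2\sa(c_j)+O(A^{-1/2})$. Then \eqref{ea} yields
\[
|\dot X_j-c_j|\le CA^{-1/2}+o(1)(1+\mathsf k),
\]
with $C$ independent of $A$. In \eqref{bcdot}, the gauge whose interval ends at $Y$ contributes $\kappa(Y)\int\chi\,m(Y)/m$, and this integral is comparable to one. All other terms are at most $C+o(1)\mathsf k$. So $\mathsf k\le C$, again independently of $A$. This determines $\theta$, and we fix $A$ so that $|\dot X_j-c_*|\le\theta$. The same computation with \eqref{cdot} gives \eqref{Xdot}.

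To bound $\cP_j$, let $\alpha^0$ be the gauge of Proposition~\ref{wall} for $c_0=c_*+\gamma/2$. Its primitive $\cP^0$ is bounded, $\cP_j-\cP^0=\alpha^0-\alpha_j+O(1)$, and $\int|q_j|\le C$. By continuity in time, it suffices to show that $(\alpha^0-\alpha_j)(X_j)\notin2\pi\Z$.

Suppose that this fails along a sequence $\delta\to0$. A limit of $\Psi(t,X_j+\cdot)$ has the eigenvalue $c_*$, and by Lemma~\ref{prof} it has none in $(c_*,c_0]$. For this limit, $\alpha_L(0,c_0)-\alpha_L(0,c_*)\in2\pi\Z$. But by (S3) this number is positive and smaller than the increase of $\alpha_L-\alpha_R$ on $[c_*,c_0]$, which is less than $2\pi$.
\end{proof}

\subsection{Repulsion between neighbours}

For $j<n$, let $\cB_j$ be $e^{-3\nu d_j/4}$ times the sum of $\kappa(Y)^2+\int_{\mathcal Z}\gd^2$ over the right end of $I_j$ and the left end of $I_{j+1}$. Here $Y$ is the end in question, $\mathcal Z$ is restricted to its component at $Y$, and each term is computed in the gauge that ends there. The prefactor is the size of $\omega$ at these ends. Let $v_j=c_{j+1}-c_j$.

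\begin{lem}\label{rep}
Write $d=d_j$. We always have $\cB_j\le e^{-\nu d/20}\cN$ and $\cN\ge e^{-2\nu d}$. Moreover:

(i) If $\cN\ge e^{-2\nu d/3}$, then $|B_j^+|+|B_{j+1}^-|\le e^{-\nu d/20}\cN$.

(ii) Otherwise, $B_j^+$ and $B_{j+1}^-$ both have the form $-\exp\big(-k(c_j)d+O(1+|v_j|d)\big)$.
\end{lem}

\begin{proof}
By Lemma~\ref{apriori} and \eqref{rate}, $\cB_j+|B_j^+|+|B_{j+1}^-|\le Ce^{-3\nu d/4}$. As $\frac34-\frac23>\frac1{20}$, this settles case (i).

Assume now that $\cN<e^{-2\nu d/3}$. We treat the end $Y=X_j+\frac56d$. At the other end the two gauges exchange their roles.

On the half of $[X_j,X_{j+1}]$ next to $X_j$, the $L^2$ norm of $\gd_j$ is at most $e^{0.225\nu d}\sqrt\cN\le e^{-\nu d/10}$. The same holds for $\gd_{j+1}$ on the other half. By \eqref{ode} and \eqref{pt}, $\eta$ and $\Psi_x$ are bounded in $L^1(X_j,X_{j+1})$. By \eqref{beta} and Lemma~\ref{adm}, so are $\beta_j$ and $a_j+\sa(c_j)$ on $[X_j,Y]$, and likewise for the gauge $j+1$. Between $X_j$ and $X_{j+1}$ we therefore have
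\begin{equation}\label{sharp}
m_i(x)\asymp e^{-k(c_i)|x-X_i|},\qquad i=j,\,j+1 .
\end{equation}

Let $\mathsf m=m_{j+1}(Y)=e^{-(\nu/6+o(1))d}$. For any fixed $R$, the $L^2$ norm of $\gd_{j+1}$ on $[Y-R,X_{j+1}+R]$ is at most $C_Re^{0.075\nu d}\sqrt\cN\le e^{-\nu d/4}=o(\mathsf m)$. By \eqref{ode}, $\eta/m_{j+1}$ varies by $o(1)$ on this interval. By \eqref{centre}, $a_{j+1}$ vanishes within $2A$ of $X_{j+1}$, and there $\eta=\nu^2/4+o(1)$. Hence
\[
\eta>0\quad\text{and}\quad\eta\asymp\mathsf m\qquad\text{at bounded distance from }Y.
\]
In that region $\beta_{j+1}=o(\mathsf m)$ and $a_{j+1}=\sa(c_{j+1})+O(\mathsf m)$, the sign being fixed by admissibility.

By the choice of $\Omega_j$, a determination of $\varphi=\alpha_j-\alpha_{j+1}-\Omega_j$ satisfies $|\beta_j|+|\varphi_x|\le C(|\varphi|+\mathsf m)$ there. By \eqref{bc} we can choose it to vanish somewhere in $[Y-\ell,Y]$. So $\varphi$ and $\beta_j$ are $O(\mathsf m)$ near $Y$. By \eqref{pt}, so is the local $L^2$ norm of $\gd_j$.

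We now evaluate \eqref{bcdot}. By \eqref{cdot} and \eqref{Xdot}, we have $\dot c_j,\dot c_{j+1}=o(\mathsf m)$, $|\kappa_{j+1}|\le C\cN/\mathsf m=o(\mathsf m)$ and $\dot Y-c_j=o(1)$. Since $T_a=1+O(\eps)$, \eqref{W} gives
\[
W_j=\eta\big(1-e^{-i(\alpha_j-\alpha_{j+1})}+O(\eps)\big)+O(\gd_{j+1}),
\]
so $2T_a\cdot W_j=(\nu^2+o(1))\eta+O(\gd_{j+1})$. Therefore $\int\chi\kappa_j=-\nu^2\int\chi\eta+o(\mathsf m)$, and \eqref{kloc} gives $-\kappa_j(Y)\asymp\mathsf m$.

Thus $-B_j^+\asymp m_j(Y)m_{j+1}(Y)$, and (ii) follows from \eqref{sharp}. In particular $\cN\ge e^{-(\nu+o(1))d}$. The contribution of $Y$ to $\cB_j$ is at most $Ce^{-3\nu d/4}\mathsf m^2=e^{-(13\nu/12+o(1))d}$. This proves the two remaining bounds.
\end{proof}

By Lemma~\ref{rep}, we can write \eqref{cdot} as
\begin{equation}\label{newton}
\dot c_j=F_{j-1}^--F_j^++O\big((\eps+e^{-\nu d_*/20})\cN\big).
\end{equation}
In case (ii), $F_j^+$ and $F_j^-$ are $-B_j^+$ and $-B_{j+1}^-$ up to factors $1+O(\eps)$. They are zero in case (i), and for $j=0,n$. They satisfy
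\begin{equation}\label{forces}
0\le F_j^\pm\le\min\big(C\cN,e^{-0.9\nu d_j}\big),\qquad F_j^+\le CF_j^-\ \text{ if }|v_j|d_j\le1 .
\end{equation}

\begin{lem}\label{total}
We have $\int_{\mathcal T}\big(\cN+\sum_jv_j^2e^{-\nu d_j/2}\big)dt\le C$.
\end{lem}

\begin{proof}
We may assume that $\mathcal T$ is compact. We first bound the term with $\kappa$ in \eqref{vir}. Integrating the second bound in \eqref{ode} from the peak gives $|\eta|+|\beta_j|\le Cm_j+u$, with $\int\omega u^2\le CD_j$. By \eqref{rate}, on the right of the peak $\int\omega\,(B_j^+/m_j)^2\le C\cB_j$, and similarly on the left. So \eqref{kloc} bounds that term by
\[
C\big(\eps D_j+|B_j^+|+|B_j^-|\big)+C\sqrt{D_j(\cB_{j-1}+\cB_j)},
\]
where $\cB_0=\cB_n=0$. We sum \eqref{vir} over $j$ and integrate. Since the $\cP_j$ are bounded and $\cB_j=o(1)\cN$, we get
\begin{equation}\label{first}
\int\cN\le C+C\int\sum_j(F_j^++F_j^-).
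\end{equation}

Next, $\dot d_j=v_j+O(\sqrt\cN)$ and $\dot v_j=O(\cN)$. Hence
\[
\frac d{dt}\big(-v_je^{-\nu d_j/2}\big)\ge\Big(\frac\nu4v_j^2-C\cN\Big)e^{-\nu d_j/2},
\]
and so
\begin{equation}\label{second}
\int v_j^2e^{-\nu d_j/2}\le o(1)\Big(1+\int\cN\Big).
\end{equation}
If $|v_j|d_j>1$, then $F_j^\pm\le v_j^2e^{-\nu d_j/2}$ by \eqref{forces}. For a large constant $Q$, \eqref{newton} and \eqref{forces} therefore give
\[
\frac d{dt}\sum_jQ^jc_j\ge\sum_j(F_j^++F_j^-)-C\sum_jv_j^2e^{-\nu d_j/2}-o(1)\cN .
\]
With \eqref{second} we obtain $\int\sum_j(F_j^++F_j^-)\le C+o(1)\int\cN$. We conclude by \eqref{first} and \eqref{second}.
\end{proof}

\subsection{Proof of Proposition~\ref{cluster}}

\begin{proof}[Proof of (b)]
By Lemmas~\ref{rep} and~\ref{total}, each $c_j$ has bounded variation, $\dot X_j-c_j\in L^2(\R_+)$, and $D_j,e^{-2\nu d_j}\in L^1(\R_+)$. So $c_j$ has a limit $c_j^\infty$, the increments of $X_j$ converge as stated, and the Lipschitz functions $d_j$ tend to infinity. The statement about the eigenvalues is \eqref{match}.

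Set $\varphi_j(t)=\alpha_j(t,X_j(t))$ and consider bounded space-time windows around $(t,X_j(t))$, with $t\to\infty$. There $\gd_j\to0$ in $L^2$. By \eqref{kappa} and \eqref{cdot}, $\partial_t\alpha_j$ tends to $0$ in $L^2$ and is bounded in $L_t^\infty L_x^2$. So $\alpha_j-\varphi_j(t)$, $a_j$ and $\beta_j$ are equicontinuous, and any limit satisfies $\alpha=\beta=0$ and $a_x=-H(a,0,c_j^\infty)$. By \eqref{centre}, $a$ is the odd solution of this equation centred at $x=c_j^\infty s$. This proves \eqref{local}. The derivatives converge by \eqref{W}.
\end{proof}

\begin{proof}[Proof of (a)]
The symmetry $\Psi\mapsto\overline\Psi(-t,-x)$ preserves the spectrum, and $\Psi\mapsto\Psi(t,-x)$ reverses its sign. So it suffices to bound from above the increase of the largest eigenvalue $\lambda$ of the cluster on an interval $[t_1,t_2]$. For $n=1$ it is $O(\eps)$, by \eqref{match}, \eqref{newton} and Lemma~\ref{total}. Let $n\ge2$.

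Take a large integer $M$, and set $R_0=M$ and $R_{i+1}=e^{3\nu R_i}$. By Lemma~\ref{total} there is $i<M$ such that $R=R_i$ and $R'=R_{i+1}$ satisfy
\begin{equation}\label{pigeon}
\sum_j\int\cN\,\mathbf 1_{R<d_j\le R'}\,dt\le C/M .
\end{equation}
Call \emph{collision} a component of $\{t\in[t_1,t_2]:d_*<R'\}$ on which $d_*$ takes a value at most $R$. Since $d_*$ is Lipschitz and $\int e^{-2\nu d_*}\le C$, there are at most $Ce^{2\nu R}$ collisions, of total length at most $Ce^{2\nu R'}$. By (S2), $\lambda$ moves by at most $C\eps e^{2\nu R'}$ during them.

Outside the collisions $d_*>R$, and we follow $\mathcal V=\max_j(c_j-j/R')$. At almost every time, $\dot{\mathcal V}=\dot c_j$ for an index $j$ that attains the maximum. If $j>1$, this index satisfies $v_{j-1}\ge1/R'$. By \eqref{forces},
\[
F_{j-1}^-\le C\cN\,\mathbf 1_{R<d_{j-1}\le R'}+R'^2e^{-0.4\nu R'}\,v_{j-1}^2e^{-\nu d_{j-1}/2}.
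\]
By \eqref{newton}, \eqref{pigeon} and Lemma~\ref{total}, the total increase of $\mathcal V$ outside the collisions is at most $C/M+C\eps$.

It remains to compare $\mathcal V$ with $\lambda$, using \eqref{match}. At an endpoint of a collision inside $(t_1,t_2)$ we have $d_*=R'$, so $|\mathcal V-\lambda|\le C(1/R'+\eps)$. At $t_1$ or $t_2$, if it lies outside the collisions, $|\mathcal V-\lambda|\le C(1/M+\eps)$. Since $e^{2\nu R}/R'=e^{-\nu R}$, summing all the contributions gives
\[
\lambda(t_2)-\lambda(t_1)\le C/M+C\eps e^{2\nu R_M}.
\]
We take $M$ large and then $\eps$ small.
\end{proof}

\appendix
\section{Construction of the gauges}\label{app}

\begin{lem}\label{gap}
(i) If $c$ is an eigenvalue of $L_\psi$ at distance at least $\gamma$ from the rest of the spectrum, then its eigenfunction defines a $C$-admissible flat gauge with a finite peak.

(ii) If $c$ is at distance at least $\gamma$ from the spectrum, then $\alpha_L(\cdot,c)$ is a $C$-admissible flat gauge with peak $+\infty$. For small $\eps$, there is a unique gauge $(c,\alpha)$ in a fixed uniform neighbourhood of it. This gauge is admissible, is $O(\eps)$-close to $\alpha_L$, and is a $C^1$ function of $\psi$.
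\end{lem}

\begin{proof}
Let $w$ be the relevant solution of $L_\psi w=cw$ and $m=|w|^2$, so that $|m_x|\le Cm$. In case (i), let $x_0$ be the median of $m$. For $x\le x_0$, take a cut-off $\zeta$ that equals $1$ on $(-\infty,x-1]$ and $0$ on $[x,\infty)$. Then $(L_\psi-c)(\zeta w)=-2i\zeta'w$. In case (i), the component of $\zeta w$ along $w$ carries at most half of its squared norm. In both cases, therefore, $\gamma^2\|\zeta w\|_{L^2}^2\le Cm(x)$. This gives $\int_{-\infty}^xm\asymp m(x)$, which implies admissibility on the left of $x_0$. The right side is symmetric.

The linearization of \eqref{gauge} in $\alpha$ is $u\mapsto(mu)_x/m$. In case (ii) its inverse is $g\mapsto m^{-1}\int_{-\infty}^xmg$, which is bounded on $L^\infty$. Since $\alpha_L$ solves \eqref{gauge} up to $O(\eps)$, the contraction principle gives the remaining statements.
\end{proof}

Let $(\psi_l)$ be a sequence with bounded energy. A \emph{profile} is a locally uniform limit of translates $\psi_l(x_l+\cdot)$ along a subsequence.

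\begin{lem}\label{prof}
Assume that the $\psi_l$ satisfy \eqref{C} with $\delta\to0$. After extraction, there are $n$ sequences $x^1_l<\dots<x_l^n$, with diverging gaps, whose profiles have the eigenvalue $c_*$. No profile has another eigenvalue in $(c_*-\gamma,c_*+\gamma)$, and profiles taken at diverging distance from all the $x_l^j$ have no eigenvalue there.

Conversely, these properties of the profiles imply \eqref{C} for large $l$, with $\gamma/2$ in place of $\gamma$ and with $\delta\to0$.
\end{lem}

\begin{proof}
Translated eigenfunctions of profiles are approximate eigenfunctions of $L_{\psi_l}$. They are asymptotically orthogonal if the centres diverge. So the only possible eigenvalue of a profile in the interval is $c_*$, and a maximal family of such centres has $n'\le n$ elements.

Suppose that the spectral subspace of $(c_*-\gamma/2,c_*+\gamma/2)$ has dimension larger than $n'$. Take a unit vector $w_l$ in it that is orthogonal to the $n'$ approximate eigenfunctions. The dimension is bounded by (S1), so any weak limit of translates of $w_l$ is a sum of eigenfunctions of a profile, with eigenvalues in $(c_*-\gamma,c_*+\gamma)$. It vanishes, by maximality, simplicity and orthogonality. As $w_l$ is bounded in $H^1$, we get $\|w_l\|_{L^\infty}\to0$. Then \eqref{square} gives $\|L_{\psi_l}w_l\|_{L^2}\ge2-o(1)$, which contradicts $|c_*|+\gamma<2$. So the dimension equals $n'$, which proves both statements.
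\end{proof}

\begin{proof}[Proof of Lemma~\ref{mod}]
It suffices to argue along a sequence with $\delta\to0$. We take the points $x^j$ of Lemma~\ref{prof}.

\smallskip\noindent\underline{Step 1. Local eigenfunctions.} On each side of $x^j$ where it has a neighbour, choose a point between $\frac9{10}$ and $\frac{19}{20}$ of the way to that neighbour, around which the energy tends to $0$ on an interval of diverging length. Beyond this point, replace $\psi$ by the nearest constant of modulus one, with a linear junction of length one. By Lemma~\ref{prof}, the new potential has exactly one eigenvalue in $(c_*-\gamma/2,c_*+\gamma/2)$, and it is $c_*+o(1)$. By Lemma~\ref{gap}, its eigenfunction $w_j$ defines a $C$-admissible flat gauge. The peak stays at bounded distance from $x^j$, and we now use it as $x^j$.

\smallskip\noindent\underline{Step 2. Approximate gauges.} For the moment let the endpoints of $I_j$ be free, within $2A$ of $x^j\pm\frac56|x^{j\pm1}-x^j|$. Let $Y$ be the right end, and normalize $|w_j(Y)|=|w_{j+1}(Y)|=1$. Near $Y$ these two functions solve the same equation up to $o(1)$. The first decays exponentially and the second grows exponentially. By Gronwall's lemma, their directions at $Y$ are uniformly transversal.

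Let $w$ solve the equation of $w_j$, with its angle chosen so that \eqref{bc} holds relative to the angle of $w_{j+1}$. This angle is unique modulo $2\pi$, because the left side of \eqref{bc} increases with $\alpha(Y)$. Angles are uniformly Lipschitz, $\ell$ is small, and $\Omega_j$ stays away from $2\pi\Z$. So $w(Y)$ is uniformly transversal to $w_{j+1}(Y)$. If $|w(Y)|=1$, then on bounded intervals around $Y$ we have
\[
w=p_1w_j+p_2w_{j+1}+o(1),\qquad p_1,p_2\in\R,\quad|p_1|\ge1/C,\quad|p_2|\le C .
\]
At a bounded distance to the left of $Y$, the angle of $w$ is thus close to that of $w_j$. From there it converges to it exponentially, since the linearized equation has the solution $1/m_j$, which decays towards the peak.

We do the same at the left end, and join the two angles at the peak, where they differ by $o(1)$. The resulting functions are uniformly admissible, and they solve \eqref{gauge} and \eqref{bc} up to $o(1)$ in the uniform norm.

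\smallskip\noindent\underline{Step 3. Exact gauges.} Let $(u_j,\dot c_j)$ be a variation of $(\alpha_j,c_j)$. The linearized problem is
\[
(m_ju_j)_x=m_j\big((1+o(1))\dot c_j+g_j\big),\qquad\int\chi\,(u_j-u_{j+1})=g_Y+O(|\dot c_j|+|\dot c_{j+1}|).
\]
Given the values of $u_j$ at the finite ends of $I_j$, the first equation determines $\dot c_j$ and a bounded $u_j$. If these end values have size at most $\mathsf k$, then $|\dot c_j|\le C\|g\|_\infty+o(1)\mathsf k$. On the side of the peak that contains an end $Y$,
\[
u_j=u_j(Y)\,m_j(Y)/m_j+O(\|g\|_\infty)+o(1)\mathsf k ,
\]
where the first term is absent if that end is infinite. The boundary conditions thus form a square system for the end values, which is diagonal up to $o(1)$, with diagonal entries comparable to one in size. So the linearized problem is uniformly invertible.

The contraction principle gives an exact solution that is $o(1)$-close to the approximate one, and it is unique in a ball of fixed radius. It is admissible, with $K$ independent of $A$, and it is $C^1$ in $\psi$ and in the endpoints. By the last display, the derivatives with respect to the endpoints of $c_j$, and of $\alpha_j$ near $x^j$, are $o(1)$.

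\smallskip\noindent\underline{Step 4. Centres.} By Lemma~\ref{adm}, for $|X-x^j|\le A/2$ the integral $\int\phi((x-X)/A)a_j$ equals $2\sa(c_j)(x^j-X)+O(\sqrt A)$. Its derivative in $X$ is $-2\sa(c_j)+O(A^{-1/2})$. So it has a unique zero $X_j$ in this range, which depends on the endpoints with derivative $o(1)$. A last contraction places the endpoints at $X_j+\frac56d_j$ and $X_j-\frac56d_{j-1}$.

In each profile, a solution that decays at a given end is unique up to a real factor. Hence different choices in Steps 1 and 2 change the approximate angles only by $o(1)$, modulo $2\pi$. By the uniqueness in Steps 3 and 4, the final objects do not depend on these choices. They are therefore $C^1$ functions of $\psi$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Be} J. Berthoumieu, \emph{Asymptotic stability of travelling waves for general nonlinear Schrödinger equations with non-zero condition at infinity}, arXiv:2504.03547.
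\bibitem{BGS} F. Béthuel, P. Gravejat, D. Smets, \emph{Asymptotic stability in the energy space for dark solitons of the Gross--Pitaevskii equation}, Ann. Sci. Éc. Norm. Supér. 48 (2015).
\bibitem{BK} T. Buckmaster, H. Koch, \emph{The Korteweg--de Vries equation at $H^{-1}$ regularity}, Ann. Inst. H. Poincaré Anal. Non Linéaire 32 (2015).
\bibitem{CLT} G. Chen, J. Liu, Y. Tian, \emph{Perturbation of the nonlinear Schrödinger equation by a localized nonlinearity}, arXiv:2508.11463.
\bibitem{CJ} S. Cuccagna, R. Jenkins, \emph{On the asymptotic stability of $N$-soliton solutions of the defocusing nonlinear Schrödinger equation}, Comm. Math. Phys. 343 (2016).
\bibitem{DZ} P. Deift, X. Zhou, \emph{Perturbation theory for infinite-dimensional integrable systems on the line. A case study}, Acta Math. 188 (2002).
\bibitem{Ga} C. Gallo, \emph{Schrödinger group on Zhidkov spaces}, Adv. Differential Equations 9 (2004).
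\bibitem{GS} P. Gravejat, D. Smets, \emph{Asymptotic stability of the black soliton for the Gross--Pitaevskii equation}, Proc. Lond. Math. Soc. 111 (2015).
\bibitem{HM} J. Holmer, N. Malik, \emph{Direct virial estimates and asymptotic stability of gray solitons}, arXiv:2611.40174.
\bibitem{HZ} J. Holmer, K. Z. Zhang, \emph{Modified scattering and asymptotic stability of dark solitons for the Gross--Pitaevskii equation}, arXiv:2612.51180.
\bibitem{JM} M. Jaulent, I. Miodek, \emph{Connection between Zakharov--Shabat and Schrödinger-type inverse-scattering transforms}, Lett. Nuovo Cimento 20 (1977).
\bibitem{KV} R. Killip, M. Vişan, \emph{KdV is well-posed in $H^{-1}$}, Ann. of Math. 190 (2019).
\bibitem{KM} M. Kowalczyk, Y. Martel, \emph{A new proof of a Liouville theorem for the one dimensional Gross--Pitaevskii equation}, arXiv:2507.03966.
\bibitem{MM} Y. Martel, F. Merle, \emph{Asymptotic stability of solitons for subcritical generalized KdV equations}, Arch. Ration. Mech. Anal. 157 (2001).
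\bibitem{MV} F. Merle, L. Vega, \emph{$L^2$ stability of solitons for KdV equation}, Int. Math. Res. Not. (2003).
\bibitem{Te} G. Teschl, \emph{Renormalized oscillation theory for Dirac operators}, Proc. Amer. Math. Soc. 126 (1998).
\bibitem{We} J. Weidmann, \emph{Spectral theory of ordinary differential operators}, Lecture Notes in Math. 1258, Springer, 1987.
\bibitem{ZS} V. E. Zakharov, A. B. Shabat, \emph{Interaction between solitons in a stable medium}, Sov. Phys. JETP 37 (1973).
\bibitem{Zh} P. E. Zhidkov, \emph{Korteweg--de Vries and nonlinear Schrödinger equations: qualitative theory}, Lecture Notes in Math. 1756, Springer, 2001.
\end{thebibliography}

\end{document}
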